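\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Enstrophy cascade for the damped-driven system]
{Enstrophy cascade for the damped-driven hyperviscous
Navier--Stokes system in a channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary solutions of the two-dimensional Navier--Stokes
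system in a periodic channel with hyperviscosity $\nu(-\Delta)^m$,
$m\ge8$, Ekman friction proportional to $\nu$, and a fixed smooth
random force. For an explicit open set of large-scale forces, we
prove that the mean enstrophy flux stays bounded away from zero as
$\nu\to0$, at all wavenumbers from the forcing range up to the
Kraichnan wavenumber $\nu^{-1/(2m)}$. No hypothesis is made on the
solutions. It follows that the enstrophy equality fails for every
inviscid limit measure, and that every such measure gives positive
mass to shear flows. When the first mode is forced strongly, the
fluxes of energy and enstrophy approach the values predicted by
the theory of the dual cascade.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec0}

The subject of this paper is the randomly driven system
\begin{equation}\label{NS}
\begin{cases}
d\omega+\bigl((u,\nabla)\omega+r\omega+\nu(-\Delta)^m\omega\bigr)dt=dW,\\
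\curl u=\omega,\quad \operatorname{div}u=0
\end{cases}
\end{equation}
in a two-dimensional periodic channel with free-slip walls. Here
$r\omega$ is the Ekman friction and $W$ is a spatially smooth Wiener
process that does not depend on $r$ and $\nu$. For $m=1$ this is the
damped Navier--Stokes system. Higher powers of the Laplacian are
customary in simulations of two-dimensional turbulence, see, for
instance, \cite{Bor}.

As long as $r>0$ is fixed, no enstrophy is lost at infinitely small
scales. Chepyzhov, Ilyin and Zelik \cite{CIZ} showed that every
finite enstrophy solution of the damped Euler system in
$\mathbb R^2$ with a steady force $g$ satisfies
\begin{equation}\label{equality}
\frac12\frac d{dt}\|\omega\|^2+r\|\omega\|^2=(\omega,\curl g),
\end{equation}
and deduced from this that the attractor is strongly compact. In
bounded domains the same equality gives upper semicontinuity of the
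attractors in the strong topology as $\nu\to0$ \cite{CIZ2}. The
absence of anomalous dissipation for long time averages is due to
Constantin and Ramos \cite{CR}.

The theory of Kraichnan \cite{Kra} and Batchelor \cite{Bat} predicts
that this balance breaks down when the friction is removed together
with the viscosity. Let $P_K$ be the projection onto wavenumbers not
exceeding $K$. For a stationary solution the mean enstrophy flux
$$
\Pi(K)=\E\bigl((u,\nabla)\omega,P_K\omega\bigr)
$$
should then remain positive in an inertial range that extends up to
$K_\nu=\nu^{-1/(2m)}$.

The rigorous flux laws of Bedrossian, Coti Zelati, Punshon-Smith and
Weber \cite{BCPW} for the dual cascade are conditional on a hypothesis
of weak anomalous dissipation. Unconditional results are available for
passive scalars, where the equation is linear \cite{BCG,BBP}. For the
nonlinear problem Kuksin \cite{Kuk} showed that the laws of
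$\sqrt\nu\,\omega$ accumulate at invariant measures $\mu_0$ of the
Euler equations; see also \cite{KS,GSV}, and \cite{Lat} for the
hyperviscous case. If $r=\rho\nu$ and $\eta$ is the injection rate of
enstrophy, then lower semicontinuity gives
\begin{equation}\label{ineq}
\int\bigl(\|(-\Delta)^{m/2}\omega\|^2+\rho\|\omega\|^2\bigr)\,
\mu_0(d\omega)\le\eta.
\end{equation}
The defect in \eqref{ineq} is the flux that reaches infinite
wavenumbers. So the question is whether the analogue of
\eqref{equality} survives in this limit.

In this work we show that it does not, if $m\ge8$. Let $\eta_e$ be the
injection rate of energy and let $\lambda_2$ be the second Dirichlet
eigenvalue of the channel. Suppose that the force is not a shear
flow, and that it acts on large scales in the sense that
\begin{equation}\label{large}
\eta<\lambda_2\,\eta_e.
\end{equation}
We prove that there are $c>0$ and $K_0$ such that, for all small $\nu$,
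every stationary solution satisfies
$$
c\le\Pi(K)\le\eta,\qquad K_0\le K\le K_\nu.
$$
The force contains no small parameter. For example, in the channel of
length $2\pi$ and width $\pi$ one may take
$$
W=b_1\beta_1(t)\sin y+b_2\beta_2(t)\cos x\sin y
$$
with arbitrary nonzero $b_1$ and $b_2$. We know of no earlier
unconditional proof that the inequality in \eqref{ineq} can be strict,
for any $m$ and any force.

The mechanism is the shearing of fluctuations by a large-scale flow,
as in the formal quasilinear theory of \cite{BNT}. The difficulty is
that the balance relations allow the fluctuations to be as large as the
mean flow, up to a factor independent of $\nu$. This is far outside the
range where linearization is valid on the viscous time scale. We show
that, with probability bounded below, the fluctuations are in fact
smaller by a power of $\nu$. The proof applies It\^o's formula to
singular functions of three known quadratic forms: the difference of
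enstrophy and energy used by Marchioro \cite{Mar}, Arnold's second
variation \cite{AK}, and a commutator form of the kind used by Wei and
Zhang \cite{WZ} for the Kolmogorov flow. The resulting estimate is a
statistical counterpart of the rigidity theorems for steady flows near
shear flows in \cite{LZ,CEW}.

The result falls short of the full prediction in two respects. It does
not cover the ordinary viscosity $m=1$, and it does not cover forces
that violate \eqref{large}; see Remark~\ref{R:limits}.

In Section~\ref{Sec1} we rescale the system and collect the balance
relations. In Section~\ref{Sec2} we study two quadratic forms for the
Euler system linearized at a shear flow.

In Section~\ref{Sec3} we prove that a solution with a large first mode
is, for most of the time, very close to a shear flow. In
Section~\ref{Sec4} we show that it then dissipates enstrophy at
wavenumbers above $K_\nu$.

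In Section~\ref{Sec5} we prove that under condition \eqref{large} the
first mode is large with probability bounded below, and obtain the main
result, Theorem~\ref{T:main}.

Finally, in Section~\ref{Sec6} we find the limiting values of both
fluxes when the first mode is forced strongly.

\section{Stationary solutions and enstrophy balance}\label{Sec1}

The channel is $\mathcal C=(\mathbb R/L\mathbb Z)\times(0,\pi)$, where
$L>0$ is arbitrary. We use the scalar product
$(f,g)=\frac2{\pi L}\int_{\mathcal C}fg\,dxdy$ with norm $\|\cdot\|$.
Let $A=-\Delta$ with Dirichlet conditions. It has an orthonormal basis
of eigenfunctions $e_j$, each proportional to $\cos kx\sin ny$ or
$\sin kx\sin ny$, with eigenvalues $\lambda_j$ in increasing order:
$$
e_1=\sin y,\qquad\lambda_1=1<\lambda_2=\min(4,\,1+4\pi^2/L^2).
$$
We call $e_j$ a \emph{shear mode} if it does not depend on $x$. Let
$P_K$ be the projection onto the modes with $\lambda_j\le K^2$, and let
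$H^s$ be the space with norm $\|f\|_s=\|A^{s/2}f\|$. Odd reflection in
$y$ identifies $H^s$ with a subspace of the Sobolev space on a torus,
so the usual product estimates apply.

We fix an integer $m\ge8$ and a number $\rho\ge0$. The precise form of
\eqref{NS} is
\begin{equation}\label{orig}
d\omega+\bigl((u,\nabla)\omega+\nu\D\omega\bigr)dt=dW,\qquad
\D=A^m+\rho,
\end{equation}
where $0<\nu\le1$, $u=-\nabla^\perp A^{-1}\omega$,
$\nabla^\perp=(-\partial_y,\partial_x)$, and $W=\sum b_j\beta_j(t)e_j$.
The $\beta_j$ are independent Brownian motions, and the $b_j$ decay
faster than any power of $j$. We set
$$
\eta(K)=\frac12\sum_{\lambda_j>K^2}b_j^2,\qquad
\eta_e(K)=\frac12\sum_{\lambda_j>K^2}\frac{b_j^2}{\lambda_j},\qquad
\eta_*=\frac12\sum_{\partial_xe_j\ne0}\Bigl(1-\frac1{\lambda_j}\Bigr)b_j^2,
$$
and $\eta=\eta(0)$, $\eta_e=\eta_e(0)$.

We use the following standard facts. Equation \eqref{orig} has at least
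one stationary solution. Every stationary solution has continuous paths
in each $H^s$, and all moments of $\|\omega\|$ are finite. See
\cite[Chapter~2]{KS} and, for powers of the Laplacian, \cite{Lat}.
Uniqueness of the stationary law is not needed: all our estimates are
uniform over stationary solutions.

\begin{definition}
The fluxes of enstrophy and energy of a stationary solution of
\eqref{orig} through the wavenumber $K$ are
$$
\Pi(K)=\E((u,\nabla)\omega,P_K\omega),\qquad
\Pi_e(K)=\E((u,\nabla)\omega,A^{-1}P_K\omega).
$$
\end{definition}

From now on $\omega(t)$ denotes the rescaled solution
$\sqrt\nu\,\omega(t/\nu)$. With a new Wiener process of the same law it
satisfies
\begin{equation}\label{slow}
d\omega+\bigl(\eps^{-1}(u,\nabla)\omega+\D\omega\bigr)dt=dW,\qquad
\eps=\nu^{3/2},
\end{equation}
and $K_\nu=\eps^{-1/(3m)}$. The nonlinear term is orthogonal to
$\omega$ and to $A^{-1}\omega$. Hence It\^o's formula for the enstrophy
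and the energy of $(1-P_K)\omega$ gives
\begin{equation}\label{flux}
\begin{aligned}
\Pi(K)&=\E(\D\omega,(1-P_K)\omega)-\eta(K),\\
\Pi_e(K)&=\E(\D\omega,A^{-1}(1-P_K)\omega)-\eta_e(K).
\end{aligned}
\end{equation}
In particular, $\E(\D\omega,\omega)=\eta$ and $\Pi(K)\le\eta$. In the
same way $\E\|\omega\|^4\le C\eta^2$.

We set
$$
a=(\omega,e_1),\qquad B=1-A^{-1},\qquad G=(B\omega,\omega).
$$
The functional $G$ is conserved by the Euler equations. We have
$Be_1=0$, and $1-\lambda_2^{-1}\le B\le1$ on the orthogonal complement
of $e_1$.

We shall need a change of measure. Let $b_1\ne0$, $\ell\ge0$, $T\ge1$,
and
\begin{equation}\label{density}
\theta=\ell\sgn a,\qquad
\mathcal Z=\exp\Bigl(\int_0^T\frac{\theta}{b_1}\,d\beta_1
-\frac12\int_0^T\frac{\theta^2}{b_1^2}\,dt\Bigr).
\end{equation}
By Girsanov's theorem, under the measure with density $\mathcal Z$ the
process $\omega$ solves \eqref{slow} on $[0,T]$ with the additional force
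$\theta e_1\,dt$, and the law of $\omega(0)$ is unchanged. For a function
$\xi(\omega)$ we write
$$
\M[\xi]=\frac1T\int_0^T\E\bigl[\mathcal Z\,\xi(\omega(t))\bigr]dt,
$$
and $\M\{\dots\}$ stands for the mean of an indicator. If $\ell=0$,
then $\M=\E$.

For a $C^2$ functional $\Phi$ on $H^0$ we put
$$
\dot\Phi=-D\Phi[(u,\nabla)\omega],\qquad
\Sl\Phi=D\Phi[\theta e_1-\D\omega]+\frac12\sum_jb_j^2D^2\Phi[e_j,e_j].
$$
Thus a dot always means the derivative along the Euler equations.
It\^o's formula gives
\begin{equation}\label{Ito}
\M\bigl[\eps^{-1}\dot\Phi+\Sl\Phi\bigr]
=\frac1T\,\E\bigl[\mathcal Z\bigl(\Phi(\omega(T))-\Phi(\omega(0))\bigr)\bigr].
\end{equation}
Whenever we use \eqref{Ito}, the derivatives of $\Phi$ grow at most
polynomially on $H^0$ and the integrand is bounded by
$C_\eps(1+\|\omega\|_m^2)$. The next lemma then justifies taking
expectations.

\begin{lemma}\label{L:bounds}
There is a constant $C_0$, depending only on $L$ and
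$\sum_{j\ge2}b_j^2$, such that for all $\eps$, $b_1$, $\ell$ and $T$
\begin{equation}\label{bounds}
\M\bigl[\|\omega-ae_1\|_m^2+G^2\bigr]\le C_0,\qquad
\E\Bigl(\frac1T\int_0^T(\D\omega,B\omega)\,dt\Bigr)^2\le C_0.
\end{equation}
In addition, $\M[a^2]\le2\eta+\ell^2$.
\end{lemma}

\begin{proof}
Since $Be_1=0$, neither $\theta$ nor $b_1$ enters the equation
$$
dG+2(\D\omega,B\omega)\,dt=2(\eta-\eta_e)\,dt+d\mathfrak m.
$$
Here $\mathfrak m$ is a martingale with
$d\langle\mathfrak m\rangle\le CG\,dt$, and $(\D\omega,B\omega)\ge G$.
For $\ell=0$, stationarity gives $\E[G+G^2]\le C$. For any $\ell$,
Gronwall's inequality propagates this bound from $t=0$ to all $t$.
Integrating the equation in time, we obtain \eqref{bounds}, because
$(\D\omega,B\omega)\ge(1-\lambda_2^{-1})\|\omega-ae_1\|_m^2$. Finally,
$\E\|\omega(0)\|^2\le\eta$, and the drift of $\|\omega\|^2$ is at most
$2\eta+\ell^2-\|\omega\|^2$.
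\end{proof}

\section{Two quadratic forms for the linearized Euler system}\label{Sec2}

In this section the constants depend only on $L$ and $m$. A bar denotes
the average in $x$. We decompose
$$
\omega=\Omega(y)+f,\qquad\Omega=\overline\omega=ae_1+Z,
$$
and set
$$
\alpha=\|f\|,\qquad N=\|Z+f\|_8.
$$
The velocity of $\Omega$ is $(U_\Omega,0)$, where
$U_\Omega=\partial_yA^{-1}\Omega$ and $U_\Omega'=-\Omega$. The velocity
of $f$ is denoted by $v$. The Euler equations take the form
\begin{equation}\label{split}
\dot\Omega=-\overline{(v,\nabla)f},\qquad
\dot f=\mathcal L_\Omega f-(v,\nabla)f-\dot\Omega,
\end{equation}
where the operator
$$
\mathcal L_\Omega f=-\partial_x\bigl(U_\Omega f-\Omega'A^{-1}f\bigr)
$$
depends linearly on $\Omega$. We have $\|v\|_{L^\infty}\le C\|f\|_1$, and
the product estimate for $vf$ in the Sobolev space of order six gives
$$
\|(v,\nabla)f\|_5\le C\bigl(\|f\|_1\|f\|_6+\|f\|_5\|f\|_2\bigr).
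$$
By interpolation we therefore obtain
\begin{equation}\label{nonlin}
\|(v,\nabla)f\|\le C\alpha^{7/4}N^{1/4},\qquad
\|\dot\Omega\|_5\le C\alpha^{9/8}N^{7/8},
\end{equation}
and also
\begin{equation}\label{interp}
\|f\|_{-1}^2\ge\alpha^{9/4}N^{-1/4}.
\end{equation}

The first form increases along the linearized flow. On functions with
$\overline f=0$ we define
$$
V=B\,\partial_x^{-1}\Lambda B,\qquad
\Lambda=\sin y\,\partial_y+\tfrac12\cos y.
$$
The operators $\Lambda$ and $\partial_x^{-1}$ are skew-symmetric,
commute with each other and preserve oddness in $y$. Hence $V$ is
symmetric and is bounded from $H^{s+1}$ to $H^s$.

\begin{lemma}\label{L:virial}
There are $c,\delta_0>0$ with the following property. Let
$\Omega=ae_1+Z_1+Z_2$, where $a\ne0$ and $\|Z_1\|_3\le\delta_0|a|$. Then
for every $f\in H^1$ with $\overline f=0$
$$
2\sgn(a)\,(Vf,\mathcal L_\Omega f)\ge
c|a|\,\|f\|_{-1}^2-C\|Z_2\|_3\|f\|^2.
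$$
\end{lemma}

\begin{proof}
Let $h=Bf$. Then
\begin{equation}\label{VL}
(Vf,\mathcal L_\Omega f)
=\bigl(\Lambda h,\,B(U_\Omega f-\Omega'A^{-1}f)\bigr).
\end{equation}
For $\Omega=e_1$ we have $U_\Omega=\Omega'=\cos y$, and \eqref{VL} equals
$(\Lambda h,B(h\cos y))$. We fix a wavenumber $k\ne0$ in $x$ and denote by
a subscript $n$ the coefficient of $e^{ikx+iny}$. Then
\begin{gather*}
(\Lambda h)_n=\tfrac12\bigl((n-\tfrac12)h_{n-1}-(n+\tfrac12)h_{n+1}\bigr),\\
(h\cos y)_n=\tfrac12(h_{n-1}+h_{n+1}),\qquad
(h\sin y)_n=\tfrac1{2i}(h_{n-1}-h_{n+1}).
\end{gather*}
With a star for complex conjugation, this gives
$$
2\operatorname{Re}\,(\Lambda h)_n(h\cos y)_n^*
=|(h\sin y)_n|^2+\tfrac{n-1}2|h_{n-1}|^2-\tfrac{n+1}2|h_{n+1}|^2.
$$
The symbol of $B$ is $B_n=1-(k^2+n^2)^{-1}$ for $n\ne0$. Since $h$ is odd,
$(h\cos y)_0=0$, and we are free to set $B_0=B_1$. We multiply by $B_n$
and sum in $n$. The right-hand side becomes
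$$
\sum_nB_n|(h\sin y)_n|^2+\frac12\sum_nn(B_{n+1}-B_{n-1})|h_n|^2.
$$
The second sum is nonnegative, because $B_n$ is nondecreasing in $|n|$.
Thus
\begin{equation}\label{positive}
2(Vf,\mathcal L_{e_1}f)\ge(1-\lambda_2^{-1})\|h\sin y\|^2.
\end{equation}
Hardy's inequality $\|g/\sin y\|\le C\|g\|_1$ and duality give
\begin{equation}\label{Hardy}
\|f\|_{-1}\le C\|h\|_{-1}\le C\|h\sin y\|\le C\|f\|.
\end{equation}

We now take $\Omega=Z_i$ in \eqref{VL} and write the second factor as
$U_{Z_i}h+g$, where
$$
g=U_{Z_i}A^{-1}f-A^{-1}(U_{Z_i}f)-B(Z_i'A^{-1}f).
$$
Multiplication by a $C^1$ function is bounded in $H^{\pm1}$, so
$\|g\|_1\le C\|Z_i\|_3\|f\|_{-1}$. Integration by parts gives
$$
2(\Lambda h,U_{Z_i}h)=(Z_ih,h\sin y),\qquad
(\Lambda h,g)=-\bigl(h\sin y,\,\partial_yg+\tfrac12g\cot y\bigr).
$$
Since $Z_i$ vanishes on the walls, $|Z_i|\le C\|Z_i\|_3\sin y$. Using
Hardy's inequality and \eqref{Hardy}, we find that
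$$
|(Vf,\mathcal L_{Z_i}f)|\le C\|Z_i\|_3\|h\sin y\|^2.
$$
Together with \eqref{positive} and \eqref{Hardy} this proves the lemma.
\end{proof}

The second form is conserved by the linearized flow. We decrease
$\delta_0$ if necessary, and assume that $\delta_0\le1$.

\begin{lemma}\label{L:Arnold}
Let $\zeta(y)$ be an odd trigonometric polynomial with
$\|\zeta\|_5<\delta_0$. There is a smooth even periodic function
$w=w[\zeta](y)$ such that, for $f\in H^1$ with $\overline f=0$,
\begin{equation}\label{conserved}
\bigl((w-A^{-1})f,\mathcal L_{e_1+\zeta}f\bigr)=0,\qquad
c\|f\|^2\le\bigl((w-A^{-1})f,f\bigr)\le C\|f\|^2.
\end{equation}
It satisfies
\begin{equation}\label{west}
\|w-1\|_{L^\infty}\le C\|\zeta\|_5,\qquad
\|w\|_{C^m}\le C(1+\|\zeta\|_{m+3}).
\end{equation}
The first two derivatives of the map $\zeta\mapsto w[\zeta]$ are bounded
from $H^5$ to $L^\infty$.
\end{lemma}

\begin{proof}
Let $\vartheta=\sin y+\zeta$. On $[0,\pi]$ the function $\vartheta'$ has
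a single zero $y_*$, which is simple and close to $\pi/2$. We set
$c_*=U_\vartheta(y_*)$ and $w=(U_\vartheta-c_*)/\vartheta'$. The numerator
and the denominator are even, so $w$ is smooth and even. With
$y_t=y_*+t(y-y_*)$ we have on $[0,\pi]$
$$
w(y)-1=-\int_0^1(\zeta+\zeta'')(y_t)\,dt\Big/\int_0^1\vartheta''(y_t)\,dt.
$$
The last denominator is bounded away from zero. This gives the first
estimate in \eqref{west}, and the second follows from the tame estimate
for a quotient in $C^m$. In one dimension $H^5\subset C^4$, so the
formula can be differentiated twice in $\zeta$ with bounded result; the
derivatives of $y_*$ are given by the implicit function theorem.

The two-sided bound in \eqref{conserved} follows from
$w-A^{-1}=B+(w-1)$. Finally,
$$
\mathcal L_\vartheta f=-c_*\partial_xf-\vartheta'\partial_x(w-A^{-1})f,
$$
and both terms are orthogonal to $(w-A^{-1})f$.
\end{proof}

\section{Concentration near shear flows}\label{Sec3}

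We fix $\delta\in(0,\delta_0)$, $\sigma\ge1$ and $\Sigma\ge2$. In this
section and the next one we distinguish three kinds of constants. The
constant $C_1$ depends only on $L$, $m$ and $\rho$. The constants $c$ and
$C$ may also depend on $\delta$ and $C_0$. The constants in $O(\cdot)$,
and the rate in $o(1)$ as $\eps\to0$, may depend on all parameters except
$\eps$. We write $X=1+\|\omega\|_m^2$, so that $\M[X]=O(1)$ by
Lemma~\ref{L:bounds}.

We set
$$
q=\eps^{3/4},\qquad J=\eps^{-1/8},\qquad R=\eps^{-2/(5m)},\qquad
Z_R=P_RZ.
$$
Since $m\ge8$, we have
\begin{equation}\label{R}
R^{3-m}\le\eps^{1/4},\quad R^{2-m}\le\eps^{3/10},\quad
R^{m+5}\le\eps^{-13/20},\quad R^3\le\eps^{-3/20}.
\end{equation}

Let $\chi_0$ and $\chi_1$ be smooth functions with values in $[0,1]$. We
require that $\chi_0=1$ on $[2,\Sigma]$, $\chi_0=0$ outside
$[1,\Sigma+1]$ and $|\chi_0'|\le2$, and that $\chi_1=1$ on
$(-\infty,1/2]$ and $\chi_1=0$ on $[1,\infty)$. We define
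$$
\chi(\omega)=\chi_0\Bigl(\frac{|a|}\sigma\Bigr)
\chi_1\Bigl(\frac{\|Z_R\|_5^2}{\delta^2\sigma^2}\Bigr)
\chi_1\Bigl(\frac G{\sigma^2}\Bigr).
$$
On the support of $\chi$ we have
$$
|a|\ge\sigma,\qquad\|Z_R\|_5\le\delta|a|,\qquad
\alpha\le C\sigma,\qquad\|\omega\|=O(1).
$$
In a neighborhood of this support we define
$$
Q(\omega)=\bigl((w-A^{-1})f,f\bigr),\qquad w=w[Z_R/a].
$$
Then $c\alpha^2\le Q\le C\alpha^2$. Since $Z_R$ lies in a
finite-dimensional space, $\chi$ and $Q$ are smooth functionals on $H^0$.

\begin{lemma}\label{L:deriv}
On the support of $\chi$ the derivatives along the Euler equations
satisfy
\begin{equation}\label{fast}
\begin{aligned}
|\dot\chi|&\le C\sigma^{-1}\alpha^{9/8}N^{7/8},\\
|\dot Q|&\le C\alpha^2\bigl(\alpha^{3/4}N^{1/4}
+\sigma^{-1}\alpha^{9/8}N^{7/8}+\eps^{3/10}\|\omega\|_m\bigr).
\end{aligned}
\end{equation}
In the direction $g=\theta e_1-\D\omega$ we have
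\begin{equation}\label{drift}
\begin{aligned}
D\chi[g]&=O(\eps^{-13/20}X),\\
|DQ[g]|&\le2(1+C_1\delta)(\D f,f)
+O\bigl((\eps^{-13/20}\alpha^2+\eps^{-3/20}\alpha)X\bigr).
\end{aligned}
\end{equation}
The quantities $D\chi[e_j]$, $D^2\chi[e_j,e_j]$ and $D^2Q[e_j,e_j]$ are
$O(\lambda_j^5)$, and
\begin{equation}\label{noise}
DQ[e_j]=O(\lambda_j^5\alpha),\qquad
\frac12\sum_jb_j^2D^2Q[e_j,e_j]\ge2(1-C_1\delta)\eta_*-O(\alpha^2).
\end{equation}
\end{lemma}

\begin{proof}
The weight $w$ and the first two factors of $\chi$ are functions of
$P_R\Omega\in H^5$. Their first derivatives are bounded by $C/\sigma$, and
their second derivatives are $O(1)$. Since $\dot G=0$, estimate
\eqref{nonlin} gives the bound for $\dot\chi$, and the same bound for
$\|\dot w\|_{L^\infty}$. By \eqref{split} and \eqref{conserved},
$$
\dot Q=(\dot wf,f)
+2\bigl((w-A^{-1})f,\ \mathcal L_{Z-Z_R}f-(v,\nabla)f\bigr).
$$
The term $(wf,U_{Z-Z_R}\partial_xf)$ vanishes. The other terms with
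$\mathcal L_{Z-Z_R}$ contain the bounded operator $\partial_xA^{-1}$, and
are therefore at most
$$
C\|Z-Z_R\|_2\,\alpha^2\le CR^{2-m}\|\omega\|_m\alpha^2.
$$
Now \eqref{fast} follows from \eqref{nonlin} and \eqref{R}.

Next, $\|P_R\overline g\|_5=O(R^{m+5}X)$ and $DG[g]=O(X)$. This gives the
bound for $D\chi[g]$, and the same bound for $\|Dw[g]\|_{L^\infty}$. We
have
$$
DQ[g]=(Dw[g]f,f)-2(Bf,\D f)-2((w-1)f,\D f).
$$
Here $0\le(Bf,\D f)\le(\D f,f)$. By the product estimate and
\eqref{west},
\begin{align*}
\|(w-1)f\|_m&\le C_1\bigl(\|w-1\|_{L^\infty}\|f\|_m+\|w-1\|_{C^m}\alpha\bigr)\\
&\le C_1\delta\|f\|_m+O(R^3X^{1/2}\alpha).
\end{align*}
Since $\|\D f\|_{-m}\le(1+\rho)\|f\|_m$, this proves \eqref{drift}.

Finally, a variation along a shear mode $e_j$ does not change $f$, so
the corresponding derivatives of $Q$ are $O(\lambda_j^5\alpha^2)$. A
variation along any other mode does not change $w$. In that case
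$DQ[e_j]=O(\alpha)$ and
$$
\tfrac12D^2Q[e_j,e_j]=((w-A^{-1})e_j,e_j)\ge(1-C_1\delta)(1-\lambda_j^{-1}).
$$
The remaining assertions follow.
\end{proof}

The following estimate is the main step of the proof. The threshold
$q$ tends to zero as a power of $\eps$, although $\sigma$ is fixed.

\begin{proposition}\label{P:conc}
We have $\M[\chi\one_{\{Q\ge q\}}]\le C\sigma^{-1/2}+o(1)$.
\end{proposition}

\begin{proof}
We apply \eqref{Ito} to $\Phi=\chi\Psi$, where
$$
\Psi=\sgn(a)\,FS,\qquad F=(Q+q)^{-9/8},\qquad S=(VP_Jf,P_Jf).
$$
All pointwise estimates below are on the support of $\chi$. We have
$|S|\le C\alpha\|P_Jf\|_1$, so $|S|$ is bounded both by
$C\alpha^{15/8}N^{1/8}$ and by $CJ\alpha^2$. Hence
\begin{equation}\label{Psi}
|\Psi|\le C\alpha^{-3/8}N^{1/8},\qquad
|\Psi|\le CJq^{-1/8}=C\eps^{-7/32}.
\end{equation}

We first estimate $\dot\Phi$ from below. We have
$$
\|(P_JVP_J-V)f\|\le\|V(1-P_J)f\|+\|(1-P_J)Vf\|\le CJ^{-7}N
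$$
and $\|\dot f\|\le C\|\omega\|_1^2=O(\|\omega\|_m)$. Therefore
$\dot S=2(Vf,\dot f)+O(J^{-7}X)$. We apply Lemma~\ref{L:virial} with
$Z_1=Z_R$ and $Z_2=Z-Z_R$. In view of \eqref{nonlin}, \eqref{interp} and
\eqref{R}, this gives
$$
\sgn(a)\dot S\ge c\sigma\alpha^{9/4}N^{-1/4}-C\alpha^{21/8}N^{3/8}
-O\bigl((\eps^{1/4}\alpha^2+\eps^{7/8})X\bigr).
$$
We multiply by $F$. We use the bounds $F\le C\alpha^{-9/4}$,
$F\le\eps^{-27/32}$ and $F\alpha^2\le C\eps^{-3/32}$, and the fact that
$F\alpha^{9/4}\ge c$ when $Q\ge q$. Since $\alpha\le N$, we obtain
$$
\sgn(a)F\dot S\ge c\sigma N^{-1/4}\one_{\{Q\ge q\}}-CN^{3/4}-O(\eps^{1/32}X).
$$
By \eqref{fast} and \eqref{Psi}, the other terms of $\dot\Phi$ are at most
$$
|\Psi|\Bigl(|\dot\chi|+\frac98\frac{|\dot Q|}{Q+q}\Bigr)
\le C\alpha^{3/8}N^{3/8}+C\sigma^{-1}\alpha^{3/4}N+O(\eps^{3/10-7/32}X).
$$
Since $\alpha\le C\sigma$, we arrive at
\begin{equation}\label{Phidot}
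\dot\Phi\ge c\sigma\chi N^{-1/4}\one_{\{Q\ge q\}}-C(1+N)-O(\eps^{1/32}X).
\end{equation}

We now show that
\begin{equation}\label{SPhi}
\Sl\Phi=O(Jq^{-9/8}X)=O(\eps^{-31/32}X).
\end{equation}
For $g=\theta e_1-\D\omega$ we have
$|DS[g]|\le C\|P_Jf\|_{m+1}\|f\|_m\le CJX$. Hence \eqref{drift} and the
bound $|S|\le CJ\alpha^2$ give
$$
D\Phi[g]=O\bigl(JF(1+\eps^{-13/20}\alpha^2+\eps^{-3/20}\alpha)X\bigr).
$$
Here $F\alpha^i\le Cq^{i/2-9/8}$ for $i=0,1,2$, while
$\eps^{-13/20}q\le1$ and $\eps^{-3/20}q^{1/2}\le1$. So this term has the
required size. Along $e_j$, the derivative of $S$ of order $i\le2$ is
$O(J\alpha^{2-i})$. By Lemma~\ref{L:deriv}, that of $F$ is
$O(\lambda_j^{5i}F(Q+q)^{-i/2})$. Therefore
$D^2\Phi[e_j,e_j]=O(\lambda_j^{10}JF)$, and \eqref{SPhi} follows.

By \eqref{Ito}, \eqref{Psi} and \eqref{SPhi} we have
$\M[\dot\Phi]=O(\eps^{1/32})$. Now \eqref{Phidot} and \eqref{bounds} give
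$$
\M\bigl[\chi N^{-1/4}\one_{\{Q\ge q\}}\bigr]\le C\sigma^{-1}+o(1).
$$
Since $\M[N^{1/4}]\le C$, the Cauchy--Schwarz inequality completes the
proof.
\end{proof}

\section{Dissipation at small scales}\label{Sec4}

We denote by
$$
I(\omega)=\bigl(\D\omega,(1-P_{K_\nu})\omega\bigr)
$$
the rate at which enstrophy is dissipated above the Kraichnan
wavenumber.

\begin{proposition}\label{P:diss}
Let $C_1\delta<1$. Then
$$
(1+C_1\delta)\,\M[I]\ge(1-C_1\delta)\,\eta_*\,
\M[\chi\one_{\{Q\le q\}}]-o(1).
$$
\end{proposition}

\begin{proof}
Let $q_1=\eps^{0.74}>q$. We define a function $\Gamma$ on $[0,\infty)$ by
$$
\Gamma'(s)=\chi_1\Bigl(\frac{\ln(s/q)}{\ln(q_1/q)}\Bigr),\qquad
\Gamma(q_1)=0.
$$
Then $\Gamma'=1$ on $[0,q]$ and $\Gamma=0$ on $[q_1,\infty)$. Moreover,
$|\Gamma|\le q_1$ and $s\Gamma''(s)=O(1/|\ln\eps|)$.

We apply \eqref{Ito} to $\Phi=\chi\Gamma(Q)$. The right-hand side is
$O(q_1)$. All terms on the left-hand side are supported in the set where
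$Q\le q_1$, and on this set $\alpha\le C\eps^{0.37}$. By \eqref{fast},
$$
\eps^{-1}\dot\Phi
=O\bigl(\eps^{-1}q_1(\alpha^{3/4}+\eps^{3/10})X\bigr)=O(\eps^{0.01}X).
$$
Hence $\M[\Sl\Phi]=o(1)$.

By Lemma~\ref{L:deriv}, the terms of $\Sl\Phi$ in which $\chi$ is
differentiated are $O(q_1\eps^{-13/20}X+\alpha)$, and the term with
$\Gamma''$ is $O(1/|\ln\eps|)$. The remainders in \eqref{drift} and
\eqref{noise} for the derivatives of $Q$ are $O(\eps^{0.09}X)$. Therefore
$$
\Sl\Phi\ge2\chi\Gamma'(Q)
\bigl((1-C_1\delta)\eta_*-(1+C_1\delta)(\D f,f)\bigr)-o(1)X.
$$
Finally, $K_\nu^{2m}=\eps^{-2/3}$, so on the same set
$$
(\D f,f)\le I+(K_\nu^{2m}+\rho)\alpha^2=I+O(\eps^{0.07}).
$$
It remains to take the mean.
\end{proof}

The next theorem combines the two propositions. It does not use
condition \eqref{large}.

\begin{theorem}\label{T:core}
For every $\gamma>0$ there is $\sigma_0=\sigma_0(\gamma,L,m,\rho,C_0)$ with
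the following property. Fix $\sigma\ge\sigma_0$, $b_1\ne0$, $\ell\ge0$ and
$T\ge1$, and let $p=\M\{|a|\ge2\sigma\}$. Then for all sufficiently
small $\eps$
$$
\M\{|a|\ge1,\ \alpha\le\eps^{1/3}\}\ge p-\gamma,\qquad
\M[I]\ge(p-\gamma)\eta_*.
$$
\end{theorem}

\begin{proof}
We may assume that $\gamma<1$. We first choose $\delta$ with
$2C_1\delta\le\gamma/4$. We have $\chi=1$ whenever
$2\sigma\le|a|\le\Sigma\sigma$ and $N\le\delta\sigma/2$. Hence
Chebyshev's inequality, Lemma~\ref{L:bounds} and
Proposition~\ref{P:conc} give
$$
\M[\chi\one_{\{Q\le q\}}]\ge
p-\frac{2\eta+\ell^2}{\Sigma^2}-\frac{4C_0}{\delta^2\sigma^2}
-C\sigma^{-1/2}-o(1).
$$
The constant $C$ does not depend on $\sigma$, $\Sigma$, $b_1$, $\ell$ and
$T$. We choose $\sigma_0$, and then $\Sigma$, so that the right-hand side
is at least $p-\gamma/2$ for small $\eps$. The first assertion follows,
since $Q\le q$ implies $\alpha\le C\eps^{3/8}$. The second one is trivial
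if $\eta_*=0$, and otherwise follows from Proposition~\ref{P:diss}.
\end{proof}

\section{Enstrophy cascade}\label{Sec5}

It remains to make the first mode large at a cost that does not depend on
$\eps$. The force $\theta e_1$ need not achieve this by itself, because the
nonlinear term could drain the first mode on the time scale $\eps$.
Condition \eqref{large} rules this out.

\begin{lemma}\label{L:steer}
Suppose that \eqref{large} holds. Then $b_1\ne0$, and for every $\sigma$
there are $\ell$ and $T$ such that $\M\{|a|\ge2\sigma\}\ge3/4$ for all
$\eps$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on all the $b_j$, but not on
$\eps$, $\ell$ and $T$. We set
$$
Y=\lambda_2\|\omega\|_{-1}^2-\|\omega\|^2
=\sum_j\Bigl(\frac{\lambda_2}{\lambda_j}-1\Bigr)(\omega,e_j)^2,\qquad
\kappa=\sum_j\Bigl(\frac{\lambda_2}{\lambda_j}-1\Bigr)b_j^2.
$$
Then $\dot Y=0$ and $\kappa=2(\lambda_2\eta_e-\eta)>0$. Only the
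coefficient with $j=1$ is positive. Hence $b_1\ne0$ and
\begin{equation}\label{Y}
(\lambda_2-1)a^2-CG\le Y\le(\lambda_2-1)a^2.
\end{equation}

Let $\varphi$ be a smooth concave function with $\varphi(s)=s$ for
$s\le1$ and $\varphi'(s)=e^{-s}$ for large $s$. Then $\varphi'>0$ and
$|\varphi''|\le C\varphi'\one_{[1,\infty)}$. The dissipation of the modes
with $j\ge2$ does not decrease $Y$. Therefore
$$
\Sl\varphi(Y)\ge\varphi'(Y)\bigl(\kappa+2(\lambda_2-1)\ell|a|
-Ca^2-CG\one_{\{Y\ge1\}}\bigr).
$$
By \eqref{Y}, the condition $Y\ge1$ implies that
$|a|\ge(\lambda_2-1)^{-1/2}$. So if $\ell$ is large and
$a^2+G\le\sqrt\ell$, then the term with $\ell|a|$ dominates both negative
terms. If $a^2+G>\sqrt\ell$, then \eqref{Y} gives, with $Y_+=\max(Y,0)$,
$$
\varphi'(Y)(a^2+G)\le C\ell^{-1/2}\varphi'(Y)(Y_++G)^2
\le C\ell^{-1/2}(1+G^2).
$$
In both cases
$$
\Sl\varphi(Y)\ge\kappa\varphi'(Y)-C\ell^{-1/2}(1+G^2).
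$$
The function $\varphi$ is bounded above, and $\E|\varphi(Y(0))|\le C$.
Hence \eqref{Ito} and \eqref{bounds} give
$$
\kappa\,\M[\varphi'(Y)]\le C\bigl(T^{-1}+\ell^{-1/2}\bigr).
$$
If $|a|\le2\sigma$, then
$\varphi'(Y)\ge\varphi'(4(\lambda_2-1)\sigma^2)>0$. It remains to take
$\ell$ and $T$ large.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{T:main}
Let $L>0$, $\rho\ge0$, and let $m\ge8$ be an integer. Suppose that
$\eta<\lambda_2\eta_e$ and that at least one forced mode is not a shear
mode. Then there are $c,\nu_0,K_0>0$ such that, for $0<\nu\le\nu_0$, every
stationary solution of \eqref{orig} satisfies
\begin{equation}\label{main}
c\le\Pi(K)\le\eta\qquad\text{for all}\quad K_0\le K\le\nu^{-1/(2m)}.
\end{equation}
If finitely many modes are forced, then $K_0$ can be taken equal to the
largest forced wavenumber. Moreover, in the variables of \eqref{orig},
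\begin{equation}\label{atom}
\mathbb P\bigl\{\|\overline\omega\|\ge\nu^{-1/2},\
\|\omega-\overline\omega\|\le1\bigr\}\ge c.
\end{equation}
\end{theorem}

\begin{proof}
By assumption $\eta_*>0$. We take $\gamma=1/4$ and $\sigma=\sigma_0$ in
Theorem~\ref{T:core}, and then choose $\ell$ and $T$ by
Lemma~\ref{L:steer}. For small $\eps$ we obtain
\begin{equation}\label{tilted}
\M[I]\ge\eta_*/2,\qquad\M\{|a|\ge1,\ \alpha\le\eps^{1/3}\}\ge1/2.
\end{equation}

We now return to the original measure. Let $\xi$ be either $I$ or the
indicator of the event in \eqref{tilted}, and let
$\xi_T=T^{-1}\int_0^T\xi(\omega(t))\,dt$. By H\"older's inequality,
$$
\M[\xi]=\E[\mathcal Z\xi_T]
\le(\E\xi_T)^{1/2}(\E\xi_T^2)^{1/4}(\E\mathcal Z^4)^{1/4}.
$$
We have $\E\xi_T=\E\xi$ by stationarity, and
$\E\mathcal Z^4\le\exp(6\ell^2T/b_1^2)$ by \eqref{density}. Since
$I\le C(\D\omega,B\omega)$, estimate \eqref{bounds} shows that
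$\E\xi_T^2\le C$. The numbers $\ell$ and $T$ do not depend on $\eps$.
Therefore $\E\xi\ge2c$, where $c>0$ is independent of $\eps$.

For the indicator this gives \eqref{atom}, because $\eps^{1/3}=\sqrt\nu$.
For $\xi=I$ and $K\le K_\nu$, identity \eqref{flux} gives
$$
\Pi(K)\ge\E I-\eta(K)\ge2c-\eta(K).
$$
We choose $K_0$ so that $\eta(K_0)\le c$, and \eqref{main} follows.
\end{proof}

The laws of the rescaled solutions are tight in $H^s$ for $s<m$, because
$\E\|\omega\|_m^2\le\eta$. Theorem~\ref{T:main} shows that the enstrophy
equality fails for all their limit points.

\begin{corollary}\label{C:limit}
Under the assumptions of Theorem~\ref{T:main}, let the laws of the
rescaled stationary solutions converge weakly on $H^0$ to $\mu_0$ along a
sequence $\nu\to0$. Then along this sequence
$$
\lim_{K\to\infty}\lim_{\nu\to0}\Pi(K)
=\eta-\int(\D\omega,\omega)\,\mu_0(d\omega)\ge c.
$$
In addition, the set of nonzero shear flows has $\mu_0$-measure at
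least~$c$.
\end{corollary}

\begin{proof}
By \eqref{flux}, we have $\Pi(K)=\eta-\eta(K)-\E(\D\omega,P_K\omega)$. For a
fixed $K$ we can pass to the limit in the last term, since
$\E\|\omega\|^4$ is bounded. We then let $K\to\infty$ and use monotone
convergence. Next, by \eqref{atom} each of the closed sets
$\{\|\overline\omega\|\ge1,\ \|\omega-\overline\omega\|\le s\}$, $s>0$, has
$\mu_0$-measure at least $c$. It remains to let $s\to0$.
\end{proof}

\begin{remark}
If only shear modes are forced, or if all forced modes have the same
eigenvalue, then the nonlinear term vanishes on their span. In these cases
there is a Gaussian stationary solution with $\Pi\equiv0$. So the force in
Theorem~\ref{T:main} must not be a shear flow. Nor can \eqref{large} be
replaced by $\eta\le\lambda_2\eta_e$: in the example of
Section~\ref{Sec0}, the choice $b_1=0$ gives equality and a solution with
zero flux, while every $b_1\ne0$ produces a cascade.
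\end{remark}

\begin{remark}\label{R:limits}
The value $m=8$ was chosen for convenience, but the method cannot be
expected to reach $m=1$. In that case the balance relations control the
vorticity only in $H^1$. At this regularity a stable shear flow may be a
limit of steady flows that are not shear flows; see \cite{LZ} for the
Couette flow. Condition \eqref{large} is used only in Lemma~\ref{L:steer}.
Finally, the constant $c$ in \eqref{main} comes from a change of measure
and may be much smaller than the true flux.
\end{remark}

\section{Strong first mode and dual cascade}\label{Sec6}

If the first mode is forced strongly, then no change of measure is needed,
and Theorem~\ref{T:core} determines both fluxes.

\begin{theorem}\label{T:dual}
Fix $L>0$, $\rho\ge0$, an integer $m\ge8$, and the coefficients $b_j$ with
$j\ge2$. Suppose that no shear mode other than $e_1$ is forced. Then for
every $\gamma>0$ there is $b_*>0$ with the following property. If
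$|b_1|\ge b_*$ and $0<\nu\le\nu_0(b_1,\gamma)$, then every stationary
solution of \eqref{orig} satisfies
$$
|\Pi(K)-\eta_*+\eta(K)|\le\gamma,\qquad|\Pi_e(K)+\eta_e(K)|\le\gamma
$$
for all $1\le K\le\nu^{-1/(2m)}$.
\end{theorem}

\begin{proof}
We take $\ell=0$. The constants in this proof do not depend on $b_1$,
$\gamma$ and $\sigma$. The functional
$\Phi=(\|\omega\|_{-1}^2+\sigma^2)^{1/2}$ is convex, and $\dot\Phi=0$. We
keep only the term with $j=1$ in the It\^o correction. Since
$\Phi\ge\max(|a|,1)$, this gives
$$
\Sl\Phi\ge\frac{b_1^2\sigma^2}{2\Phi^3}
-(1+\rho)\bigl(|a|+\|\omega-ae_1\|_m^2\bigr).
$$
By \eqref{Ito} and Lemma~\ref{L:bounds},
$b_1^2\sigma^2\,\E\Phi^{-3}\le C(1+|b_1|)$. If $|a|\le2\sigma$ and
$G\le\sigma^2$, then $\Phi\le C\sigma$. Hence
$$
\mathbb P\{|a|\le2\sigma\}\le C\sigma(1+|b_1|)b_1^{-2}+C_0\sigma^{-4}.
$$
We choose $\sigma\ge\sigma_0$, and then $b_*$, so that the right-hand side
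is at most $\gamma$. Theorem~\ref{T:core} now gives
$\E I\ge(1-2\gamma)\eta_*$ for small $\nu$.

On the other hand, $\eta-\eta_e=\eta_*$ by our assumption on the force. The
balance relation for $G$ therefore gives
$$
\eta_*=\E(\D\omega,B\omega)\ge
(1-\lambda_2^{-1})\,\E\bigl(\D\omega,(P_{K_\nu}-P_1)\omega\bigr)
+(1-K_\nu^{-2})\,\E I.
$$
Thus, for small $\nu$,
$$
|\E I-\eta_*|\le C\gamma,\qquad
\E\bigl(\D\omega,(P_{K_\nu}-P_1)\omega\bigr)\le C\gamma.
$$
The dissipation of energy above $K_\nu$ is at most $K_\nu^{-2}\,\E I$, which
tends to zero. Substituting these bounds into \eqref{flux}, we obtain both
estimates with $C\gamma$ in place of $\gamma$. This suffices, since $\gamma$
is arbitrary.
\end{proof}

\begin{remark}
Suppose that, apart from $e_1$, the force acts at a single wavenumber $k_f$
and injects energy there at the rate $P$. Then Theorem~\ref{T:dual} says
that, up to an error $\gamma$,
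\begin{alignat*}{3}
\Pi_e(K)&=-P,\qquad&\Pi(K)&=-P,\qquad&&1\le K<k_f,\\
\Pi_e(K)&=0,\qquad&\Pi(K)&=(k_f^2-1)P,\qquad&&k_f\le K\le K_\nu.
\end{alignat*}
All of this energy goes to the largest scale. All of the injected enstrophy
$k_f^2P$, except the part $P$ that accompanies the energy, passes through
the inertial range. These are the fluxes of Kraichnan's dual cascade in a
bounded domain.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK}
V.\,I. Arnold and B.\,A. Khesin,
\emph{Topological Methods in Hydrodynamics},
Springer, New York, 1998.

\bibitem{Bat}
G.\,K. Batchelor,
Computation of the energy spectrum in homogeneous two-dimensional
turbulence,
\emph{Phys. Fluids} \textbf{12}, Suppl. II (1969), 233--239.

\bibitem{BBP}
J. Bedrossian, A. Blumenthal and S. Punshon-Smith,
Lagrangian chaos and scalar advection in stochastic fluid mechanics,
\emph{J. Eur. Math. Soc.} \textbf{24} (2022), 1893--1990.

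\bibitem{BCG}
J. Bedrossian, M. Coti Zelati and N. Glatt-Holtz,
Invariant measures for passive scalars in the small noise inviscid limit,
\emph{Comm. Math. Phys.} \textbf{348} (2016), 101--127.

\bibitem{BCPW}
J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber,
Sufficient conditions for dual cascade flux laws in the stochastic 2d
Navier--Stokes equations,
\emph{Arch. Ration. Mech. Anal.} \textbf{237} (2020), 103--145.

\bibitem{Bor}
V. Borue,
Spectral exponents of enstrophy cascade in stationary two-dimensional
homogeneous turbulence,
\emph{Phys. Rev. Lett.} \textbf{71} (1993), 3967--3970.

\bibitem{BNT}
F. Bouchet, C. Nardini and T. Tangarife,
Kinetic theory of jet dynamics in the stochastic barotropic and 2D
Navier--Stokes equations,
\emph{J. Stat. Phys.} \textbf{153} (2013), 572--625.

\bibitem{CIZ}
V.\,V. Chepyzhov, A.\,A. Ilyin and S.\,V. Zelik,
Strong trajectory and global $W^{1,p}$-attractors for the damped-driven
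Euler system in $\mathbb R^2$,
arXiv:1511.03873.

\bibitem{CIZ2}
V.\,V. Chepyzhov, A.\,A. Ilyin and S.\,V. Zelik,
Vanishing viscosity limit for global attractors for the damped
Navier--Stokes system with stress free boundary conditions,
arXiv:1706.00607.

\bibitem{CR}
P. Constantin and F. Ramos,
Inviscid limit for damped and driven incompressible Navier--Stokes
equations in $\mathbb R^2$,
\emph{Comm. Math. Phys.} \textbf{275} (2007), 529--551.

\bibitem{CEW}
M. Coti Zelati, T.\,M. Elgindi and K. Widmayer,
Stationary structures near the Kolmogorov and Poiseuille flows in the 2d
Euler equations,
\emph{Arch. Ration. Mech. Anal.} \textbf{247} (2023), Paper No.~12.

\bibitem{GSV}
N. Glatt-Holtz, V. \v{S}ver\'ak and V. Vicol,
On inviscid limits for the stochastic Navier--Stokes equations and related
models,
\emph{Arch. Ration. Mech. Anal.} \textbf{217} (2015), 619--649.

\bibitem{Kra}
R.\,H. Kraichnan,
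Inertial ranges in two-dimensional turbulence,
\emph{Phys. Fluids} \textbf{10} (1967), 1417--1423.

\bibitem{Kuk}
S.\,B. Kuksin,
The Eulerian limit for 2D statistical hydrodynamics,
\emph{J. Stat. Phys.} \textbf{115} (2004), 469--492.

\bibitem{KS}
S. Kuksin and A. Shirikyan,
\emph{Mathematics of Two-Dimensional Turbulence},
Cambridge University Press, Cambridge, 2012.

\bibitem{Lat}
M. Latocca,
Construction of high regularity invariant measures for the 2D Euler
equations and remarks on the growth of the solutions,
\emph{Comm. Partial Differential Equations} \textbf{48} (2023), 22--53.

\bibitem{LZ}
Z. Lin and C. Zeng,
Inviscid dynamical structures near Couette flow,
\emph{Arch. Ration. Mech. Anal.} \textbf{200} (2011), 1075--1097.

\bibitem{Mar}
C. Marchioro,
An example of absence of turbulence for any Reynolds number,
\emph{Comm. Math. Phys.} \textbf{105} (1986), 99--106.

\bibitem{WZ}
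D. Wei and Z. Zhang,
Enhanced dissipation for the Kolmogorov flow via the hypocoercivity method,
\emph{Sci. China Math.} \textbf{62} (2019), 1219--1232.

\end{thebibliography}

\end{document}
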